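\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\HH{\mathbb H}\def\E{\mathbb E}
\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cH{\mathcal H}\def\cP{\mathcal P}\def\cS{\mathcal S}

\begin{document}

\title{On the Typical Size of Bessel Periods of Siegel and Orthogonal Modular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that almost all Bessel periods of a holomorphic cusp form on $O(2,n)$, $n\ge3$, are smaller than their root mean square by a power of the logarithm, and we prove the upper bound half of a central limit theorem for them. The constants are those predicted by random matrix theory. We need two standard assumptions on the Hecke eigenvalues, which are known for Siegel eigenforms of degree two that are not Saito--Kurokawa lifts. For such a form we thus obtain, unconditionally, the upper bound in the Keating--Snaith conjecture for its twists by class group characters, a family of $L$-functions of degree eight. We also save a power $1/8+o(1)$ of the logarithm in the bound for its Fourier coefficients at almost all fundamental discriminants. The matching lower bounds remain open.
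\end{abstract}

\section{Introduction}

\subsection{Background and motivation}

Luca, Radziwi\l\l\ and Shparlinski~\cite{LRS} proved that
$$
|\tau(m)|\le m^{11/2}(\log m)^{-1/2+o(1)}
$$
for almost all $m$, although $\tau(m)/m^{11/2}$ has mean square of order one. They also gave a conditional central limit theorem for $\log|\tau(m)|$, which the work of Newton and Thorne~\cite{NT} and of Thorner~\cite{Th} has since made unconditional.

The question behind this work is how large a typical period of a modular form is. Most periods are not multiplicative. Their squares are central values of $L$-functions, whose distribution is the subject of the conjectures of Keating and Snaith~\cite{KS}. For coefficients of half-integral weight forms, the upper bound half of the conjecture comes from the work of Radziwi\l\l\ and Soundararajan~\cite{RS} on quadratic twists. For related work on toric periods, see~\cite{BB,BBR}.

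All these results concern $GL(2)$. For a fixed form of higher rank, the closest result we know is due to J\"a\"asaari, Lester and Saha~\cite{JLS}. Assuming the Generalised Riemann Hypothesis, they bound a fractional moment of the $L$-values attached to a Siegel cusp form of degree two and weight $k$, and deduce that
\begin{equation}\label{eq:JLS}
a(T)\ll(\det T)^{k/2-1/2}(\log\det T)^{-1/28+o(1)}
\end{equation}
for its fundamental Fourier coefficients.

Here we treat the groups $O(2,n)$ for all $n\ge3$, with no hypothesis on zeros. The case $n=3$ is that of Siegel forms. We follow~\cite{RS} in comparing the periods with a short Euler product. This requires a mean square twisted by Hecke eigenvalues, which we evaluate without using $L$-functions. We realise the twisted periods as the periods of a modular form of higher level, compute its Petersson norm by counting isotropic lines, and apply the equidistribution of horospheres. The degree of the underlying $L$-functions therefore plays no role.

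We do not prove the lower bound half of the conjecture. Our exponents are expected to be optimal, but this is not established here.

\subsection{Notation}

We write $\log_2X=\log\log X$ and $\log_3X=\log\log_2X$. Implied constants, and the positive constants $A$ and $\delta$, may depend on all the data fixed in this section. The last two may change from line to line.

\medskip\noindent{\it Lattices.} Fix $n\ge3$ and an even positive definite lattice $L_0$ of rank $n-2$. With $U$ the hyperbolic plane, put
$$
L=U\oplus L_0(-1),\qquad M=\Z e\oplus L\oplus\Z f,\qquad Q(\alpha e+x+\beta f)=\alpha\beta+Q(x),
$$
where $Q$ is the quadratic form and $(x,y)=Q(x+y)-Q(x)-Q(y)$. The signatures are $(1,n-1)$ and $(2,n)$. We write $L^*$ for the dual lattice, $L_p=L\otimes\Z_p$, and $|\cdot|$ for a fixed Euclidean norm on $L_\R$. A prime is {\it good\/} if $p\nmid2\det L$.

Two self-dual $\Z_p$-lattices in the same quadratic space have {\it type\/} $\nu=(\nu_1,\dots,\nu_s)$ if they can be written as orthogonal sums
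\begin{equation}\label{eq:type}
\Lambda_0\oplus\bigoplus_{i\le s}\langle e_i,f_i\rangle\qquad\text{and}\qquad\Lambda_0\oplus\bigoplus_{i\le s}\langle p^{-\nu_i}e_i,p^{\nu_i}f_i\rangle,
\end{equation}
with $Q(e_i)=Q(f_i)=0$ and $(e_i,f_i)=1$. Lattices of type $(1)$ are {\it neighbours}. When we prescribe the type of two $\Z$-lattices at some good primes, we understand that they agree at all other primes.

\medskip\noindent{\it Cusp forms.} Let $\cC$ be a component of $\{y\in L_\R:Q(y)>0\}$. For $z=x+iy\in\HH=L_\R+i\cC$ put $Z(z)=-Q(z)e+z+f$. The symbol $O^+$ denotes the isometries preserving $\cC$, respectively $\C^*Z(\HH)$. A cusp form of weight $k\ge1$ is an $O^+(M)$-invariant holomorphic function $F$ on $\C^*Z(\HH)$, homogeneous of degree $-k$, such that $Q(y)^{k/2}F(z)$ is bounded, where $F(z)=F(Z(z))$. We write
$$
F(z)=\sum_{v\in L^*\cap\cC}a(v)\exp(2\pi i(v,z)),\qquad b(v)=a(v)Q(v)^{n/4-k/2}.
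$$
This is the Rankin--Selberg normalisation, in which $b(v)$ has mean square of order one.

Both $L$ and $M$ are alone in their genera~\cite[Corollary~1.13.3]{Nik}. Hence every lattice in the genus of $M$ is $gM$ with $g\in O^+(M_\Q)$, and similarly for $L$. Put $F_{gM}(Z)=F(g^{-1}Z)$. We fix a nonzero {\it Hecke eigenform\/} $F$. By this we mean that for good $p$ and $\nu\in\{(1),(1,1),(2)\}$, the mean of $F_{M'}$ over all $M'$ of type $\nu$ at $p$ relative to $M$ equals $\omega_p(\nu)F$ for a scalar $\omega_p(\nu)$. We write $p^{n/2}\lambda(p)F$ for the sum of $F_{M'}$ over the neighbours of $M$ at $p$.

\medskip\noindent{\it Periods.} For $d>0$, let $\cH_d$ be the space of $O^+(L)$-invariant functions on $\{v\in L^*\cap\cC:Q(v)=d\}$. It has finite dimension, and carries the inner product
$$
\langle\phi,\psi\rangle=\sum_{[v]}\frac{\phi(v)\overline{\psi(v)}}{\#\mathrm{Stab}(v)},
$$
where $[v]$ runs over the orbits. For $v\in(gL)^*$ put $\phi(gL,v)=\phi(g^{-1}v)$, and for good $p$ define
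$$
T_p\phi(v)=p^{-(n-3)/2}\sum_{L'}\phi(L',v),
$$
summed over the neighbours $L'$ of $L$ at $p$ with $v\in L'^*$. These operators commute. They are self-adjoint, since $\langle T_p\phi,\psi\rangle$ is a sum over the classes of triples $(L',L'',v)$, weighted by the reciprocals of the orders of their automorphism groups, and being neighbours is a symmetric relation.

Choose any orthonormal basis of each $\cH_d$ consisting of joint eigenfunctions $\sigma$, with $T_p\sigma=t_p(\sigma)\sigma$. The {\it Bessel periods\/} of $F$ are the numbers
$$
B(\sigma)=\langle b,\sigma\rangle.
$$
Finally, fix an integer $q\ge1$ and a nonempty set $\cD\subseteq Q(L^*)$ with $\cD+q\Z=\cD$. Let $\cF(X)$ be the union of the bases of the $\cH_d$ with $d\in\cD$ and $X/2<d\le X$, and let $\E$ denote the average over $\sigma\in\cF(X)$.

\subsection{Main Results}

We use the following assumptions on $F$.
\begin{itemize}
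\item[(A1)] For some $0\le\theta<1/2$ and all good $p$,
$$
\omega_p(1)\ll p^{-n/2+\theta},\qquad\omega_p(1,1)\ll p^{1-n+2\theta},\qquad\omega_p(2)\ll p^{-n+2\theta}.
$$
\item[(A2)] For some $r>0$ we have $\sum_{p\le X}\lambda(p)^2/p=r\log_2X+O(1)$, where $p$ runs over good primes.
\end{itemize}
By Macdonald's formula~\cite{Mac}, Assumption~A1 holds if the Satake parameters of $F$ are at most $p^\theta$ in absolute value, so it is much weaker than the Ramanujan conjecture. Assumption~A2 is Selberg's orthonormality relation. Both are expected whenever the standard $L$-function of $F$ is a product of $r$ distinct unitary cuspidal $L$-functions.

\begin{theorem}\label{thm:typ}
Assume A1 and A2. Then
$$
|B(\sigma)|\le(\log X)^{-r/4+o(1)}
$$
for all but $o(\#\cF(X))$ elements $\sigma\in\cF(X)$, as $X\to\infty$.
\end{theorem}

All moments below the second are correspondingly small.

\begin{theorem}\label{thm:mom}
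Assume A1 and A2. For fixed $0<\kappa<1$,
$$
\E|B(\sigma)|^{2\kappa}\ll(\log X)^{r\kappa(\kappa-1)/2}(\log_2X)^{O(1)}.
$$
\end{theorem}

Next, we have the Gaussian upper bound. Here and below $\log0=-\infty$.

\begin{theorem}\label{thm:CLT}
Assume A1 and A2. For fixed $u\in\R$, the proportion of $\sigma\in\cF(X)$ with
$$
\frac{\log|B(\sigma)|^2+\frac r2\log_2X}{\sqrt{r\log_2X}}\ge u
$$
is at most
\begin{equation}\label{eq:tail}
\int_u^\infty e^{-t^2/2}\frac{dt}{\sqrt{2\pi}}+o(1)\qquad(X\to\infty).
\end{equation}
\end{theorem}

For Siegel forms no assumption is needed. Let $\cP(X)$ be the set of pairs $(\Delta,\xi)$, where $-\Delta$ is a fundamental discriminant with $X/2<\Delta\le X$ and $\xi$ is a character of the class group of $\Q(\sqrt{-\Delta})$. Let $\Theta_\xi$ be the theta series of $\xi$. The central values below are nonnegative by~\eqref{eq:FM}.

\begin{theorem}\label{thm:Sieg}
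Let $F$ be a cuspidal Hecke eigenform of even weight $k$ for $Sp_4(\Z)$ which is not a Saito--Kurokawa lift. Let $a(T)$ be its Fourier coefficients and $\pi$ its automorphic representation. Then, as $X\to\infty$:
\begin{itemize}
\item[(i)] for fixed $u$, the proportion of $(\Delta,\xi)\in\cP(X)$ with
$$
\frac{\log L(1/2,\pi\times\Theta_\xi)+\frac12\log_2X}{\sqrt{\log_2X}}\ge u
$$
is at most~\eqref{eq:tail};
\item[(ii)] for fixed $0<\kappa<1$,
$$
\frac1{\#\cP(X)}\sum_{(\Delta,\xi)\in\cP(X)}L(1/2,\pi\times\Theta_\xi)^\kappa\le(\log X)^{\kappa(\kappa-1)/2+o(1)};
$$
\item[(iii)] for all but $o(X)$ fundamental discriminants $-\Delta$ with $X/2<\Delta\le X$,
$$
\max_{4\det T=\Delta}|a(T)|\le\Delta^{k/2-1/2}(\log\Delta)^{-1/8+o(1)}.
$$
\end{itemize}
\end{theorem}

Thus, at the cost of an exceptional set of density zero, part~(iii) removes the Generalised Riemann Hypothesis from~\eqref{eq:JLS} and replaces $1/28$ by $1/8$.

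\section{Preparations}

\subsection{Neighbours and a fundamental domain}

Let $p$ be odd and let $\Lambda$ be a self-dual $\Z_p$-lattice of rank $m\ge3$. We use the following standard facts (see~\cite{Kn} and~\cite[Section~3.1]{CL}).
\begin{itemize}
\item[(N1)] The neighbours $\Lambda'$ of $\Lambda$ correspond bijectively to the isotropic lines in $\Lambda/p\Lambda$. In~\eqref{eq:type} the line is spanned by $e_1$, and $\Lambda\cap\Lambda'$ is the preimage of its orthogonal complement.
\item[(N2)] There are $p^{m-2}+O(p^{m-3})$ isotropic lines. Exactly $p^{m-2}$ of them are not orthogonal to a given one.
\item[(N3)] Two distinct neighbours of $\Lambda$ have type $(1,1)$ if their lines are orthogonal, and type $(2)$ otherwise.
\end{itemize}
For (N3), lift the lines by Hensel's lemma to vectors $e_1,e_2$, respectively $e_1,f_1$, as in~\eqref{eq:type}.

Let $\cS=\{\eta\in\cC:Q(\eta)=1\}$, a hyperbolic space. By reduction theory (see~\cite{Bor} and~\cite[Chapter~12]{Rat}), $O^+(L)$ has a finite-sided fundamental polyhedron $\Pi\subset\cS$, covered by finitely many sets of the form
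\begin{equation}\label{eq:cusp}
\{\alpha c+\beta(c'+x)\in\cS:\ 0<\beta\le A,\ x\perp c,c',\ |x|\le A\}.
\end{equation}
Here $c,c'$ are rational isotropic vectors with $(c,c')=1$.

\begin{lemma}\label{lem:cusp}
Let $Y\ge1$. The set $\{\eta\in\Pi:|\eta|>Y\}$ has volume $O(1/Y)$. There are $O(X^{n/2}/Y)$ vectors $v\in L^*\cap\R_{>0}\Pi$ with $X/2<Q(v)\le X$ and $|v|>Y\sqrt X$.
\end{lemma}

\begin{proof}
On~\eqref{eq:cusp} we have $|\eta|\asymp\alpha\asymp1/\beta$, and the volume element is a multiple of $\beta^{n-3}d\beta\,dx$. This gives the first claim. For the second, write $v=\alpha c+\beta c'+x$. The coordinates have bounded denominators and satisfy $0<\beta\ll\sqrt X/Y$, $|x|\ll\beta$ and $\alpha\ll X/\beta$. Each $\beta$ thus contributes $O(X\beta^{n-3})$ vectors, and we sum over $\beta$.
\end{proof}

\subsection{Averages of Hecke eigenvalues}

Extend $T_p$ and $t_p$ to $T_\ell$ and $t_\ell$ by complete multiplicativity. For good $p$ put
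$$
\mu_p(j)=p^{-j(n-3)/2}\sum[L_p:\Lambda_1\cap\dots\cap\Lambda_j]^{-1},
$$
summed over all closed walks $L_p,\Lambda_1,\dots,\Lambda_j=L_p$ in which consecutive lattices are neighbours.

\begin{lemma}\label{lem:mu}
We have $\mu_p(1)=0$, $\mu_p(2)=1+O(1/p)$ and $\mu_p(4)\ll1$.
\end{lemma}

\begin{proof}
The first claim is clear and the second follows from (N2). Now take $j=4$, and note that all self-dual lattices have the same volume. The walks which visit only two lattices contribute $O(p^{-2(n-3)}p^{n-2}p^{-1})=O(1)$. In any other walk, some lattice is adjacent to two distinct ones, so the index is at least $p^2$ by (N1). It therefore suffices to show that there are $O(p^{2n-4})$ walks.

This is clear for those with $\Lambda_1=\Lambda_3$. Otherwise, by (N3), $\Lambda_1\cap\Lambda_3$ has index $p^2$ in $\Lambda_1$. Since $\Lambda_1\cap\Lambda_2\cap\Lambda_3$ has index at most $p^2$ in $\Lambda_2$, it equals $\Lambda_1\cap\Lambda_3$. By (N1), $\Lambda_2$ is determined by $\Lambda_1\cap\Lambda_2$, and hence by a subgroup of index $p$ in $\Lambda_1/(\Lambda_1\cap\Lambda_3)$. This leaves one choice for each of the $O(p^{2n-4})$ pairs $(\Lambda_1,\Lambda_3)$ of type $(2)$, and at most $p+1$ choices for each of the $O(p^{2n-5})$ pairs of type $(1,1)$.
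\end{proof}

\begin{lemma}\label{lem:trace}
We have $\#\cF(X)\asymp X^{n/2}$, and for $\ell$ coprime to $2q\det L$,
$$
\E\,t_\ell(\sigma)=\prod_{p^j\|\ell}\mu_p(j)+O(\ell^AX^{-\delta}).
$$
\end{lemma}

\begin{proof}
The sum of $t_\ell(\sigma)$ over $\cF(X)$ is a trace. We compute it in the basis of indicator functions of the orbits $[v]$, with $v\in\R_{>0}\Pi$. Write $\ell=p_1\cdots p_s$. The diagonal entry at $[v]$ is $\ell^{-(n-3)/2}$ times the number of walks from $L$ to a lattice $L'$, with $i$-th step to a neighbour at $p_i$, such that $v$ lies in the dual of every lattice visited and $(L',v)$ is isometric to $(L,v)$. Each entry is $O(\ell^A)$.

Let $Y\ge2$. By Lemma~\ref{lem:cusp}, discarding the $v$ with $|v|>Y\sqrt X$ costs $O(\ell^AX^{n/2}/Y)$. Suppose that for one of the remaining $v$ a walk with $L'\ne L$ is counted. Then $v$ is fixed by a rational isometry $h\ne1$ with $\ell hL\subseteq L$. This $h$ preserves the positive definite form
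$$
x\mapsto\frac{(x,v)^2}{2Q(v)}-Q(x),
$$
which has coefficients $O(Y^2)$ and fixed determinant. So $h$ has entries $O(Y^A)$, and there are only $O((\ell Y)^A)$ possible $h$ in total. Each fixes a proper subspace, and thus $O((Y\sqrt X)^{n-1})$ of our vectors. We discard these too, together with those over the boundary of $\Pi$.

The vectors which are left represent distinct orbits, and only closed walks count for them. Their diagonal entry is therefore a product, over $p^j\|\ell$, of functions of $v$ modulo $p^jL_p$ with mean values $\mu_p(j)$. The condition $Q(v)\in\cD$ depends on $v$ modulo $qL$, and is independent of these functions by the Chinese Remainder Theorem.

The region
$$
\{v\in\R_{>0}\Pi:\ X/2<Q(v)\le X,\ |v|\le Y\sqrt X\}
$$
is defined by boundedly many inequalities of degree at most two. By Davenport's lemma~\cite{Dav}, it contains the expected number of points from each coset of $q\ell L$, up to $O((Y\sqrt X)^{n-1})$. Using Lemma~\ref{lem:cusp} for its volume, we find that the trace is
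$$
cX^{n/2}\Big(\prod_{p^j\|\ell}\mu_p(j)+O\big(\ell^A(Y^{-1}+Y^AX^{-1/2})\big)\Big)
$$
with a constant $c>0$. Take $Y$ to be a small power of $X$, and divide by the case $\ell=1$.
\end{proof}

\subsection{Averages weighted by the periods}

Let $u_x$, for $x\in L_\R$, be the isometry of $M_\R$ given by
$$
e\mapsto e,\qquad x'\mapsto x'-(x,x')e\quad(x'\in L_\R),\qquad f\mapsto f+x-Q(x)e.
$$
Then $u_xZ(z)=Z(z+x)$. In this subsection $\ell,\ell_1,\ell_2$ are squarefree products of good primes. Define
\begin{equation}\label{eq:Fl}
F^{(\ell)}=\ell^{-(n-1)/2}\sum_{L'}\ \sum_{x\in L/(L\cap L')}F_{u_x(\Z e\oplus L'\oplus\Z f)},
\end{equation}
where $L'$ runs over the lattices which are neighbours of $L$ at every $p\mid\ell$. The summand is
$$
\sum_{v\in L'^*\cap\cC}a(L',v)\exp(2\pi i(v,z-x)),
$$
and the sum over $x$ picks out $v\in L^*$, with a factor $\ell$. Hence
\begin{equation}\label{eq:coef}
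F^{(\ell)}(z)=\sum_{v\in L^*\cap\cC}T_\ell a(v)\exp(2\pi i(v,z)).
\end{equation}

We define the Petersson product $\langle F_1,F_2\rangle$ as the mean value of $F_1\overline{F_2}Q(y)^k$ on any congruence quotient of $\HH$ on which it is defined. It is invariant under $O^+(M_\Q)$. We may assume that $\langle F,F\rangle=1$.

\begin{lemma}\label{lem:norm}
Under Assumption~A1, we have $\langle F^{(\ell_1)},F^{(\ell_2)}\rangle=\prod_{p^j\|\ell_1\ell_2}m_p(j)$, with real numbers
$$
m_p(1)=\frac{\lambda(p)}{\sqrt p}\big(1+O(1/p)\big),\qquad m_p(2)=1+O(p^{2\theta-1}).
$$
\end{lemma}

\begin{proof}
We first show that if two lattices $M',M''$ in the genus of $M$ have types $\nu_p\in\{(1),(1,1),(2)\}$ at finitely many good primes, then
\begin{equation}\label{eq:sph}
\langle F_{M'},F_{M''}\rangle=\prod_p\omega_p(\nu_p).
\end{equation}
We may take $M''=M$. Applying the eigenvalue relations one prime at a time shows that~\eqref{eq:sph} holds on average over $M'$ of the given types. So it suffices to see that $O^+(M)$ is transitive on these $M'$.

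Locally, $O(M_p)$ is transitive by Witt's theorem. In~\eqref{eq:type} the lattice $\Lambda_0$ has rank at least $n-2\ge1$. Hence the stabiliser of $M'_p$ in $O(M_p)$ contains a reflection, as well as the maps $e_1\mapsto\epsilon e_1$, $f_1\mapsto\epsilon^{-1}f_1$ for all units $\epsilon$. It follows that the rotations of trivial spinor norm are already transitive. Strong approximation~\cite[104:4]{OM} now gives~\eqref{eq:sph}. By symmetry, this also shows that the $\omega_p(\nu)$ are real.

At $p\mid\ell$, the lattices in~\eqref{eq:Fl} run once, and independently for different $p$, over the neighbours of $M_p$ attached to the lines
$$
\langle x+\alpha e\rangle,\qquad\langle x\rangle\subset L/pL\ \text{isotropic},\quad\alpha\in\Z/p\Z.
$$
By (N2) there are $N'=p^{n-1}(1+O(1/p))$ such lines, among $N=p^n(1+O(1/p))$ isotropic lines in $M/pM$. So~\eqref{eq:sph} gives the product formula, with
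$$
m_p(1)=p^{-(n-1)/2}N'\omega_p(1)=\sqrt p\,\lambda(p)N'/N.
$$
Each of the $N'$ lines is orthogonal to $O(p^{n-2})$ of them and not orthogonal to $p^{n-1}$ of them. By (N3),
$$
m_p(2)=p^{1-n}N'\Big(1+O\big(p^{n-2}|\omega_p(1,1)|\big)+p^{n-1}\omega_p(2)\Big),
$$
and Assumption~A1 completes the proof.
\end{proof}

The next lemma is proved by the thickening argument of Margulis, as in~\cite[Section~2]{KM}. We include the proof because we need uniformity in the level. We give $L_\R/L$ volume one.

\begin{lemma}\label{lem:horo}
For $\eta\in\cS$ and $0<t\le1$,
$$
t^{2k}\int_{L_\R/L}F^{(\ell_1)}\overline{F^{(\ell_2)}}(x+it\eta)\,dx=\langle F^{(\ell_1)},F^{(\ell_2)}\rangle+O\big((\ell_1\ell_2|\eta|)^At^\delta\big).
$$
\end{lemma}

\begin{proof}
Let $G$ be the identity component of $O(M_\R)$. Let $a_t\in G$ fix $L$ and send $e,f$ to $te,f/t$, so that it acts on $\HH$ by $z\mapsto tz$. As $n\ge3$, the group $G$ is simple of real rank two. Hence there are $s$ and $\delta>0$ such that
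\begin{equation}\label{eq:decay}
\langle a_t\phi,\phi'\rangle\ll t^\delta\|\phi\|_s\|\phi'\|_s\qquad(0<t\le1)
\end{equation}
for all smooth vectors of all unitary representations of $G$ without nonzero invariant vectors, where $\|\cdot\|_s$ is a Sobolev norm of order $s$ (see~\cite{Cow} and~\cite[Section~2.4]{KM}).

Let $\Gamma\subset G\cap O(M)$ be the principal congruence subgroup of level $\ell_1\ell_2$. Its covolume is $O((\ell_1\ell_2)^A)$, and by (N1) it fixes all the lattices occurring in $F^{(\ell_1)}$ and $F^{(\ell_2)}$. Put
$$
\Phi(g)=F^{(\ell_1)}(gZ(i\eta))\overline{F^{(\ell_2)}(gZ(i\eta))}.
$$
Since $(Z(z),\overline{Z(z)})=4Q(y)$, this is the value of $F^{(\ell_1)}\overline{F^{(\ell_2)}}Q(y)^k$ at the image of $i\eta$ under $g$. Its mean on $\Gamma\backslash G$ is $\langle F^{(\ell_1)},F^{(\ell_2)}\rangle$.

For a fixed $\eta_0\in\cS$, the holomorphic functions $Z\mapsto F_{M'}(gZ)$ are uniformly bounded near $Z(i\eta_0)$, and hence so are their derivatives. Moreover, $Z(i\eta)$ is the image of $Z(i\eta_0)$ under an element of $G$ with entries $O(|\eta|)$. Thus the left-invariant derivatives of $\Phi$ of order at most $s+1$ are $O(W)$, where $W=(\ell_1\ell_2|\eta|)^A$.

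Choose $\psi\in C_c^\infty(L_\R)$ whose translates by $L$ sum to $1$. The quantity to be evaluated is $I=\int\psi(x)\Phi(u_xa_t)\,dx$. Let $P\subset G$ be the stabiliser of $\R f$. On the open set of products $u_xh$ with $h\in P$, Haar measure is $dx\,dh$, with $dh$ right invariant. Let $\chi\ge0$ be a smooth function on $P$ of integral one, supported within $\epsilon$ of the identity, with derivatives of order at most $s$ of size $O(\epsilon^{-A})$. Put $\Psi(u_xh)=\psi(x)\chi(h)$. The map $h\mapsto a_t^{-1}ha_t$ does not expand $P$, so
$$
I=\int_G\Psi(g)\Phi(ga_t)\,dg+O(\epsilon W).
$$
Fold this integral to $\Gamma\backslash G$. The sum $\sum_{\gamma\in\Gamma}\Psi(\gamma g)$ has $O(1)$ nonzero terms, because $\Gamma\subset O(M)$ and $\Psi$ is supported in a fixed compact set. Applying~\eqref{eq:decay} to the functions of mean zero on $\Gamma\backslash G$, we get
$$
I=\langle F^{(\ell_1)},F^{(\ell_2)}\rangle+O\big(\epsilon W+(\ell_1\ell_2)^A\epsilon^{-A}Wt^\delta\big).
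$$
It remains to take $\epsilon$ to be a small power of $t$.
\end{proof}

We now have the twisted mean square estimate.

\begin{lemma}\label{lem:twist}
Assume A1. For real $c_\ell$ with $|c_\ell|\le1$,
$$
\E|B(\sigma)|^2\Big(\sum_{\ell\le R}c_\ell t_\ell(\sigma)\Big)^2\ll\sum_{\ell_1,\ell_2\le R}c_{\ell_1}c_{\ell_2}\prod_{p^j\|\ell_1\ell_2}m_p(j)+R^AX^{-\delta}.
$$
In particular, $\E|B(\sigma)|^2\ll1$.
\end{lemma}

\begin{proof}
Let $H=\sum c_\ell F^{(\ell)}$ and $b_H=\sum c_\ell T_\ell b$, and consider
$$
I=X^{-k}\int_\Pi\int_{L_\R/L}|H(x+i\eta/\sqrt X)|^2\,dx\,d\eta.
$$
By~\eqref{eq:coef}, Parseval's identity and unfolding,
$$
I=X^{-k}\sum_{[v]}\frac{|b_H(v)|^2Q(v)^{k-n/2}}{\#\mathrm{Stab}(v)}\int_\cS\exp\big(-4\pi(v,\eta)/\sqrt X\big)\,d\eta.
$$
If $Q(v)\le X$, the last integral is $\gg1$, as one sees from the unit ball in $\cS$ around $v/\sqrt{Q(v)}$. Keep only the terms with $Q(v)\in\cD\cap(X/2,X]$, and expand $b_H$ in the basis of each $\cH_d$. Since $\#\cF(X)\asymp X^{n/2}$, the left side of the claimed inequality is $O(I)$.

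On the other hand, use Lemma~\ref{lem:horo} for $|\eta|\le Y$. For $|\eta|>Y$, use Lemma~\ref{lem:cusp} and the bound $Q(y)^k|H|^2\ll R^A$. With $Y$ a small power of $X$, this gives $I\ll\langle H,H\rangle+R^AX^{-\delta}$. Now apply Lemma~\ref{lem:norm}.
\end{proof}

\subsection{A typical set}

From now on we assume A1 and A2, and $X$ is large. Call a quantity {\it negligible\/} if it is $O((\log X)^{-C})$ for every fixed $C$. Put
$$
\varrho=1-2\theta,\qquad J=\lfloor(\log_2X)^2\rfloor,\qquad P_0=e^J,\qquad P_1=X^{1/J^4}.
$$
Until the end of Section~\ref{sec:CLT}, sums and products over $p$ are restricted to $P_0<p\le P_1$. By our assumptions, $\lambda(p)^2/p\ll P_0^{-\varrho}$ and
\begin{equation}\label{eq:V}
V=\sum_p\frac{\lambda(p)^2}p=r\log_2X+O(\log_3X).
\end{equation}
For $\sigma\in\cF(X)$ define
$$
\zeta_p=\frac{\lambda(p)t_p(\sigma)}{\sqrt p},\qquad S=\sum_p\zeta_p,
$$
$$
E(w)=\prod_p(1+w\zeta_p)=\sum_{j\ge0}s_jw^j,\qquad D(w)=\sum_{j\le J^3}s_jw^j.
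$$
All averages below involve only $t_\ell$ with $\ell\le P_1^{2J^3}=X^{o(1)}$, so the error terms of Lemmas~\ref{lem:trace} and~\ref{lem:twist} are negligible in total. In particular, Lemmas~\ref{lem:mu} and~\ref{lem:trace} give, for complex $|w|\le1$,
\begin{equation}\label{eq:D}
\E D(w)=1+o(1),\qquad\E|D(w)|^2\le\prod_p\Big(1+\frac{|w|^2\lambda(p)^2\mu_p(2)}p\Big)+o(1)\ll e^{|w|^2V}.
\end{equation}

We do not assume any bound for the individual $t_p(\sigma)$. Instead we work on the set $\cG$ of $\sigma\in\cF(X)$ satisfying
$$
\Big|\sum_p\zeta_p^2-V\Big|\le1,\qquad\sum_p\zeta_p^4\le P_0^{-\varrho/2},\qquad|s_J|\le1.
$$

\begin{lemma}\label{lem:good}
A negligible proportion of $\cF(X)$ lies outside $\cG$. Uniformly for $\sigma\in\cG$ and complex $|w|\le1$,
$$
D(w)=(1+o(1))\exp\big(wS-w^2V/2+O(|w|^2)\big).
$$
\end{lemma}

\begin{proof}
Let $V'=\sum_p\lambda(p)^2\mu_p(2)/p=V+o(1)$. By Lemmas~\ref{lem:mu} and~\ref{lem:trace}, and up to negligible errors, the averages of $(\sum_p\zeta_p^2-V')^2$ and $\sum_p\zeta_p^4$ are both at most
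$$
\sum_p\frac{\lambda(p)^4\mu_p(4)}{p^2}\ll VP_0^{-\varrho},
$$
and the average of $s_J^2$ is at most $V'^J/J!$. Markov's inequality gives the first claim.

For $\sigma\in\cG$ we have $|\zeta_p|\le P_0^{-\varrho/8}$ and $\sum_p|\zeta_p|^3=o(1)$. Hence
\begin{equation}\label{eq:E}
E(w)=\exp\big(wS-w^2V/2+O(|w|^2)\big)\qquad(|w|\le2).
\end{equation}
Suppose that $|S|>J^2$. On the circle $|w|=J/|S|$ we have $E(w)=e^{wS}+O(e^JV/J^2)$. The formulas of Cauchy and Stirling then give
$$
s_J=\frac{S^J}{J!}\big(1+O(VJ^{-3/2})\big),
$$
contradicting $|s_J|\le1$. So $|S|\le J^2$. Now~\eqref{eq:E} on $|w|=2$ gives $|s_j|\le2^{-j}e^{O(J^2)}$. For $|w|\le1$ it follows that $|D(w)-E(w)|\le2^{-J^3}e^{O(J^2)}$, while $|E(w)|\ge e^{-O(J^2)}$. This proves the second claim.
\end{proof}

\begin{lemma}\label{lem:exp}
For real $|s|\le1$,
$$
\E\,\mathbf 1_\cG\,e^{sS}\ll e^{s^2V/2},\qquad\E\,\mathbf 1_\cG|B(\sigma)|^2e^{sS}\ll e^{(s+s^2/2)V}.
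$$
\end{lemma}

\begin{proof}
Put $w=s/2$. On $\cG$ we have $e^{sS}\ll e^{w^2V}D(w)^2$ by Lemma~\ref{lem:good}, so the first bound follows from~\eqref{eq:D}.

For the second, apply Lemma~\ref{lem:twist} with $c_\ell=\prod_{p\mid\ell}w\lambda(p)/\sqrt p$, where $\ell$ is a product of at most $J^3$ distinct primes in our range. Without the restriction on the number of prime factors, the double sum there would be
$$
\prod_p\Big(1+\frac{2w\lambda(p)m_p(1)}{\sqrt p}+\frac{w^2\lambda(p)^2m_p(2)}p\Big)\ll e^{(2w+w^2)V},
$$
by Lemma~\ref{lem:norm}. By Rankin's trick, the terms added in removing the restriction contribute at most $2^{-J^3}\prod_p(1+O(\lambda(p)^2/p))$, which is negligible. Hence $\E|B(\sigma)|^2D(w)^2\ll e^{(2w+w^2)V}$, and the result follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:typ}}

Taking $s=-1$ in Lemma~\ref{lem:exp}, we obtain $\E\,\mathbf 1_\cG|B(\sigma)|^2e^{V/2-S}\ll1$. By Markov's inequality and Lemma~\ref{lem:good},
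\begin{equation}\label{eq:key}
\log|B(\sigma)|^2\le S-V/2+\log_3X
\end{equation}
outside a proportion $O(1/\log_2X)$ of $\cF(X)$. Lemmas~\ref{lem:mu} and~\ref{lem:trace} give $\E S^2\ll V$, so $|S|\le V^{2/3}$ for almost all $\sigma$. The theorem now follows from~\eqref{eq:V}.

\section{Proof of Theorem~\ref{thm:mom}}

Since $\E|B(\sigma)|^2\ll1$ and $\kappa<1$, H\"older's inequality and Lemma~\ref{lem:good} show that the complement of $\cG$ makes a negligible contribution. On $\cG$ we write
$$
|B(\sigma)|^{2\kappa}=\big(|B(\sigma)|^2e^{(\kappa-1)S}\big)^\kappa\big(e^{\kappa S}\big)^{1-\kappa}.
$$
By H\"older's inequality and Lemma~\ref{lem:exp}, the contribution of $\cG$ is $O(e^{cV})$, where
$$
c=\kappa\Big(\kappa-1+\frac{(\kappa-1)^2}2\Big)+\frac{(1-\kappa)\kappa^2}2=\frac{\kappa(\kappa-1)}2.
$$
We conclude by~\eqref{eq:V}.

\section{Proof of Theorem~\ref{thm:CLT}}\label{sec:CLT}

By~\eqref{eq:V} and~\eqref{eq:key}, it suffices to show that $S/\sqrt V$ is asymptotically standard normal. We use a device of McLeish~\cite{McL}. Fix $s\in\R$ and put $w=is/\sqrt V$. By Lemma~\ref{lem:good},
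$$
D(w)=e^{s^2/2}\exp\big(isS/\sqrt V\big)+o(1)
$$
uniformly on $\cG$. By~\eqref{eq:D}, $\E|D(w)|^2$ is bounded in terms of $s$. The Cauchy--Schwarz inequality therefore shows that the complement of $\cG$ contributes $o(1)$ to $\E D(w)=1+o(1)$. Hence
$$
\E\exp\big(isS/\sqrt V\big)=e^{-s^2/2}+o(1),
$$
and L\'evy's continuity theorem finishes the proof.

\section{Proof of Theorem~\ref{thm:Sieg}}

\subsection{Siegel forms as the case $n=3$}

Let $L$ be the lattice of integral symmetric $2\times2$ matrices with $Q=\det$, so that $L=U\oplus\langle-2\rangle$. Then $L^*$ consists of the half-integral matrices, $\HH$ is the Siegel upper half space, and
$$
O^+(L)=PGL_2(\Z),\qquad O^+(M)=\{\pm1\}\times PSp_4(\Z)
$$
(see~\cite[Section~1]{GN}). Since $k$ is even, $F$ is a Hecke eigenform in our sense. Its coefficients are the usual $a(T)$, because $T$ is equivalent to its adjugate. Also, $\lambda(p)$ is the trace of the spin Satake parameter.

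By Weissauer~\cite{We}, the Satake parameters have absolute value one, so A1 holds with $\theta=0$. By Pitale, Saha and Schmidt~\cite{PSS}, $\pi$ transfers to a self-dual cuspidal representation of $GL(4)$. Its Rankin--Selberg square has a simple pole at $1$. As the Satake parameters are bounded, this gives A2 with $r=1$.

Let $-\Delta<-4$ be fundamental, with class group $\mathrm{Cl}$ of order $h=h(\Delta)$. Then $\cH_{\Delta/4}$ is the space of functions on $\mathrm{Cl}$ invariant under inversion, with $\langle\phi,\psi\rangle=\frac12\sum_{T\in\mathrm{Cl}}\phi(T)\overline{\psi(T)}$. Passing to a neighbour means restricting the form $T$ to a sublattice of index $p$ in $\Z^2$ and dividing by $p$. Thus $T_p\phi(T)=\sum_{\mathfrak p}\phi(T\mathfrak p)$, summed over the ideals of norm $p$.

We may therefore take as our basis the functions $\sigma_\xi=(\xi+\bar\xi)/\sqrt h$ for the pairs $\xi\ne\bar\xi$, and $\sigma_\xi=\sqrt{2/h}\,\xi$ for real $\xi$. In both cases
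\begin{equation}\label{eq:Bxi}
|B(\sigma_\xi)|\asymp h^{-1/2}\Big|\sum_{T\in\mathrm{Cl}}b(T)\xi(T)\Big|.
\end{equation}
The generalised B\"ocherer conjecture, proved by Furusawa and Morimoto~\cite{FM}, states that for $\Delta>4$
\begin{equation}\label{eq:FM}
\Big|\sum_{T\in\mathrm{Cl}}a(T)\xi(T)\Big|^2=C_F\Delta^{k-1}L(1/2,\pi\times\Theta_\xi),
\end{equation}
where $C_F>0$ depends only on $F$. Consequently
\begin{equation}\label{eq:LB}
L(1/2,\pi\times\Theta_\xi)\asymp\frac h{\sqrt\Delta}|B(\sigma_\xi)|^2.
\end{equation}
Finally, for every fixed real $j$ we have (see~\cite{GS})
\begin{equation}\label{eq:h}
\sum_{\substack{X/2<\Delta\le X\\-\Delta\ \mathrm{fundamental}}}\big(h(\Delta)/\sqrt\Delta\big)^j\asymp_jX.
\end{equation}
In particular, $\#\cP(X)\asymp X^{3/2}$.

\subsection{Concluding the proof}

To prove (i), fix a large $R$. Let $\cD$ consist of the numbers $\Delta/4$ such that $-\Delta\equiv1\pmod4$ or $-\Delta\equiv8,12\pmod{16}$, and $p^2\nmid\Delta$ for $2<p\le R$. This set is periodic. It includes all fundamental discriminants, and only $O(X/R)$ others up to $X$.

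For fundamental $-\Delta$, the class number formula for orders gives $\dim\cH_{\Delta m^2/4}\ll h(\Delta)m^{5/4}$. With~\eqref{eq:h}, this shows that $\sum_{d\le X}(\dim\cH_d)^2\ll X^2$. By the Cauchy--Schwarz inequality, the nonfundamental discriminants account for $O(X^{3/2}R^{-1/2})$ elements of $\cF(X/4)$.

The map $(\Delta,\xi)\mapsto\sigma_\xi$ sends $\cP(X)$ onto the rest of $\cF(X/4)$. It is two-to-one apart from $O(X\log X)$ real characters. By~\eqref{eq:h}, all but $o(X^{3/2})$ pairs have $h\le\sqrt X\log_2X$, and for these~\eqref{eq:LB} gives
$$
\log L(1/2,\pi\times\Theta_\xi)\le\log|B(\sigma_\xi)|^2+O(\log_3X).
$$
Theorem~\ref{thm:CLT} now yields (i) with an extra term $O(R^{-1/2})$, whose implied constant does not depend on $R$. Let $R\to\infty$.

For (ii), take $\kappa<\kappa'<1$. By~\eqref{eq:LB}, H\"older's inequality, \eqref{eq:h} and Theorem~\ref{thm:mom}, the average in question is
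$$
\ll\big(\E|B(\sigma)|^{2\kappa'}\big)^{\kappa/\kappa'}\le(\log X)^{\kappa(\kappa'-1)/2+o(1)},
$$
where $\E$ refers to $\cF(X/4)$. Let $\kappa'\to\kappa$.

For (iii), Fourier inversion on $\mathrm{Cl}$ and~\eqref{eq:Bxi} give
$$
\max_{T\in\mathrm{Cl}}|b(T)|\ll h^{-1/2}\sum_\xi|B(\sigma_\xi)|.
$$
By Theorem~\ref{thm:mom} with $\kappa=1/2$, the last sum is at most $X^{1/2}(\log X)^{-1/8+o(1)}$ for all but $o(X)$ discriminants. By~\eqref{eq:h} with $j=-1$, we also have $h\ge\sqrt X/\log_2X$ for all but $o(X)$ of them. Since $|a(T)|\asymp\Delta^{k/2-3/4}|b(T)|$, the proof is complete.

\section{Comments}

The saving has a different source from that in~\cite{LRS}. There, a prime $p$ changes a proportion $1/p$ of the coefficients by a factor of order one. Here it changes all the periods, but only by a factor of the shape $1+O(p^{-1/2})$. Indeed, Lemma~\ref{lem:norm} says that weighting by $|B(\sigma)|^2$ moves the mean of $t_p(\sigma)$ from $0$ to about $\lambda(p)/\sqrt p$. This shift has the same form for every $n$, which is why the exponents depend only on $r$. For $n=3$, the sum~\eqref{eq:Fl} at a prime is the middle term in Andrianov's formula~\cite{An} for the action of a Hecke operator on Fourier coefficients.

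For $n\ge4$, the refined Gan--Gross--Prasad conjecture~\cite{Liu} relates $|B(\sigma)|^2$ to central values of $L$-functions of degree about $n^2$. Theorems~\ref{thm:typ}--\ref{thm:CLT} do not depend on it.

Equality is expected in Theorem~\ref{thm:CLT} whenever there is no local obstruction to the nonvanishing of the periods. The usual route to a lower bound, even for a positive proportion of $\sigma$, needs a twisted moment of $|B(\sigma)|$ beyond the second. Parseval's identity does not provide one.

\begin{thebibliography}{99}

\bibitem{An} A. N. Andrianov, `Euler products corresponding to Siegel modular forms of genus 2', {\it Russian Math. Surveys}, {\bf 29} (1974).

\bibitem{BB} V. Blomer and F. Brumley, `Simultaneous equidistribution of toric periods and fractional moments of $L$-functions', {\it J. Eur. Math. Soc.}, {\bf 26} (2024).

\bibitem{BBR} V. Blomer, F. Brumley and M. Radziwi\l\l, `Joint Linnik problems', arXiv:2603.05609.

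\bibitem{Bor} A. Borel, {\it Introduction aux groupes arithm\'etiques}, Hermann, 1969.

\bibitem{CL} G. Chenevier and J. Lannes, {\it Automorphic forms and even unimodular lattices}, Springer, 2019.

\bibitem{Cow} M. Cowling, `Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples', {\it Lecture Notes in Math.}, {\bf 739}, Springer, 1979.

\bibitem{Dav} H. Davenport, `On a principle of Lipschitz', {\it J. London Math. Soc.}, {\bf 26} (1951).

\bibitem{FM} M. Furusawa and K. Morimoto, `On the Gross--Prasad conjecture with its refinement for $(SO(5),SO(2))$ and the generalized B\"ocherer conjecture', {\it Compos. Math.}, {\bf 160} (2024).

\bibitem{GS} A. Granville and K. Soundararajan, `The distribution of values of $L(1,\chi_d)$', {\it Geom. Funct. Anal.}, {\bf 13} (2003).

\bibitem{GN} V. A. Gritsenko and V. V. Nikulin, `Siegel automorphic form corrections of some Lorentzian Kac--Moody Lie algebras', {\it Amer. J. Math.}, {\bf 119} (1997).

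\bibitem{JLS} J. J\"a\"asaari, S. Lester and A. Saha, `On fundamental Fourier coefficients of Siegel cusp forms of degree 2', {\it J. Inst. Math. Jussieu}, {\bf 22} (2023).

\bibitem{KS} J. P. Keating and N. C. Snaith, `Random matrix theory and $L$-functions at $s=1/2$', {\it Comm. Math. Phys.}, {\bf 214} (2000).

\bibitem{KM} D. Y. Kleinbock and G. A. Margulis, `Bounded orbits of nonquasiunipotent flows on homogeneous spaces', {\it Amer. Math. Soc. Transl. Ser. 2}, {\bf 171} (1996).

\bibitem{Kn} M. Kneser, `Klassenzahlen definiter quadratischer Formen', {\it Arch. Math.}, {\bf 8} (1957).

\bibitem{Liu} Y. Liu, `Refined global Gan--Gross--Prasad conjecture for Bessel periods', {\it J. Reine Angew. Math.}, {\bf 717} (2016).

\bibitem{LRS} F. Luca, M. Radziwi\l\l\ and I. E. Shparlinski, `On the typical size and cancelations among the coefficients of some modular forms', arXiv:1308.6606.

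\bibitem{Mac} I. G. Macdonald, {\it Spherical functions on a group of $p$-adic type}, Ramanujan Institute, Madras, 1971.

\bibitem{McL} D. L. McLeish, `Dependent central limit theorems and invariance principles', {\it Ann. Probab.}, {\bf 2} (1974).

\bibitem{NT} J. Newton and J. A. Thorne, `Symmetric power functoriality for holomorphic modular forms', I and II, {\it Publ. Math. IH\'ES}, {\bf 134} (2021).

\bibitem{Nik} V. V. Nikulin, `Integral symmetric bilinear forms and some of their applications', {\it Math. USSR Izv.}, {\bf 14} (1980).

\bibitem{OM} O. T. O'Meara, {\it Introduction to quadratic forms}, Springer, 1963.

\bibitem{PSS} A. Pitale, A. Saha and R. Schmidt, `Transfer of Siegel cusp forms of degree 2', {\it Mem. Amer. Math. Soc.}, {\bf 232} (2014).

\bibitem{RS} M. Radziwi\l\l\ and K. Soundararajan, `Moments and distribution of central $L$-values of quadratic twists of elliptic curves', {\it Invent. Math.}, {\bf 202} (2015).

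\bibitem{Rat} J. G. Ratcliffe, {\it Foundations of hyperbolic manifolds}, 2nd ed., Springer, 2006.

\bibitem{Th} J. Thorner, `Effective forms of the Sato--Tate conjecture', {\it Res. Math. Sci.}, {\bf 8} (2021); arXiv:2002.10450.

\bibitem{We} R. Weissauer, {\it Endoscopy for $GSp(4)$ and the cohomology of Siegel modular threefolds}, Lecture Notes in Math., {\bf 1968}, Springer, 2009.

\end{thebibliography}

\end{document}
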